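\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prob}{Problem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}

\begin{document}
\title{\textbf{The least stability threshold of a smooth hypersurface}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We find the optimal lower bound for the stability threshold of a smooth hypersurface of dimension $n$ and degree $d\ge n$. For $d>n$ it is attained exactly by the hypersurfaces with an Eckardt point.
\end{abstract}

\section{Introduction}

Let $X\subset\mathbb{P}^{n+1}$ be a smooth complex hypersurface of dimension $n\ge2$ and degree $d\ge2$, and let $L=\mathcal{O}_X(1)$. For a prime divisor $E$ over $X$, write $A(E)$ for the log discrepancy. The stability threshold (\cite{FO}, \cite{BJ}) is
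\[
\delta(L)=\inf_E\frac{A(E)}{S(E)},\qquad S(E)=\frac1d\int_0^\infty \operatorname{vol}(L-tE)\,dt .
\]
When $d\le n+1$, $X$ is Fano, and it is uniformly K-stable if and only if $\delta(L)>n+2-d$.

A point $x\in X$ is called an \emph{Eckardt point} if the tangent hyperplane section at $x$ is a cone with vertex $x$. Such points are extremal for log canonical thresholds. Cheltsov \cite{Ch} proved that Tian's invariant satisfies $\alpha(L)\ge\min\{1,n/d\}$. For $d>n$, a hyperplane section has log canonical threshold $n/d$ only if it is a cone. This was conjectured by Cheltsov and Park \cite{CP} and proved by de Fernex, Ein and Musta\c{t}\u{a} \cite{dFEM}. We consider the corresponding question for $\delta$.

\begin{prob}\label{prob}
Given $n$ and $d$, what is the least value of $\delta(L)$, and which hypersurfaces attain it?
\end{prob}

The closest results are due to Abban and Zhuang. In \cite{AZ1} they proved $\delta(L)\ge(n+1)/d$ and the K-stability of hypersurfaces of index two. They also solved Problem \ref{prob} for cubic surfaces, and found the value $n(n+1)/(n+d-1)$ for the local threshold at an Eckardt point of a Fano hypersurface, under a semistability assumption on the base of the cone. In \cite{AZ2} they proved K-stability for index $r\ge3$ and $n\ge r^3$. The index one case is due to Fujita \cite{Fu}. See \cite{XZ} for a survey and \cite{LX} for recent work on quartics.

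We prove the following, with no generality assumption on $X$.

\begin{thm}\label{main}
Let $X$ be a smooth hypersurface of dimension $n$ and degree $d\ge n$. Then
\[
\delta(L)\ge\frac{n(n+1)}{n+d-1}.
\]
Equality holds if $X$ has an Eckardt point. When $d>n$, equality holds only in this case.
\end{thm}

Fermat hypersurfaces have Eckardt points. So Problem \ref{prob} is solved in the whole range $d>n$ of the Cheltsov--Park conjecture, and the least value is also determined for $d=n$. For Fano hypersurfaces of index one, the bound $\delta(-K_X)\ge1+\frac1n$ becomes the optimal bound $\delta(-K_X)\ge\frac{n+1}{2}$.

The inequality in Theorem \ref{main} comes from an estimate valid in all degrees.

\begin{thm}\label{gen}
Let $X$ be a smooth hypersurface of dimension $n\ge2$ and degree $d\ge2$. Every prime divisor $E$ over $X$ satisfies
\[
(n+1)S(E)\le\Bigl(1+\frac{d-1}{\min\{n,d\}}\Bigr)A(E).
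\]
\end{thm}

For $d<n$ this says $\delta(L)\ge d(n+1)/(2d-1)$, which exceeds $n+2-d$ when $2d>n+2$. We do not obtain the optimal constant for $d<n$, and we do not classify the equality cases for $d=n$.

As in \cite{AZ1}, we estimate $S(E)$ by filtering sections along a plane section of $X$. Our plane, however, is defined over a valued extension of $\C(X)$ and is adapted to $E$. It is constructed in Section \ref{secline}. Its main property, Lemma \ref{transport}, is a valuative analogue of the freeness of rational curves through a general point \cite[II.3]{Kol}. The plane section may have bad reduction, and Section \ref{seccurve} bounds the resulting loss. The main estimate is \eqref{mainineq}.

\section{Expected vanishing order and norms}

Put $R_k=H^0(X,kL)$ and $N_k=\dim R_k\sim dk^n/n!$. Let $f_1,\dots,f_{N_k}$ be a basis compatible with the filtration by $\ord_E$. Such a basis maximizes $\sum\ord_E f_i$, and by \cite{BJ}
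\begin{equation}\label{Slim}
S(E)=\lim_{k\to\infty}\frac{1}{kN_k}\sum_i\ord_Ef_i .
\end{equation}
We also use $T(E)=\sup\{\ord_E(f)/k:\ k\ge1,\ 0\ne f\in R_k\}$.

Let $(K,u)$ be a valued field with valuation ring $O$. A lattice $\Lambda$ in a finite dimensional vector space $V$ is the $O$-span of a basis. When $V=K^m$, we write $\cov\Lambda$ for the valuation of the determinant of that basis.

Norms are written additively. Thus a norm on $V$ is a function of the form $\nu(\sum c_ie_i)=\min_i(u(c_i)+\nu(e_i))$ for some basis $\{e_i\}$. Norms induce norms on subspaces, quotients and exterior powers (see \cite{BE}). Let $\deg(\Lambda,\nu)$ be the norm of a generator of $\det\Lambda$. This number is additive in short exact sequences and increasing in $\nu$. Consequently, if $\nu'\ge\nu$ on $V$ and $\nu'\ge\nu+b$ on a subspace $V'$, then
\begin{equation}\label{mono}
\deg(\Lambda,\nu)\le\deg(\Lambda,\nu')-b\dim V' .
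\end{equation}
An injective linear map $\rho:V\to K^m$ defines the norm $\nu_\rho(f)=\min_ju(\rho(f)_j)$. In this case $\deg(\Lambda,\nu_\rho)$ is the least valuation of a maximal minor of $\rho$, computed in a basis of $\Lambda$.

\section{A plane section adapted to a valuation}\label{secline}

Fix $E$, and write $v=\ord_E$, $A=A(E)$ and $\F=\C(X)$. Let $O_v$ be the valuation ring, and let $x$ be the generic point of the center of $v$ on $X$.

A general line through a given point of $X$ is transversal to $X$. So we can choose coordinates $[x_0:\dots:x_{n+1}]$ such that $x_0\neq0$ at $x$, the point $[0:\dots:0:1]$ is not on $X$, and the line joining it to $x$ meets $X$ in $d$ distinct points. Let $F$ be the equation of $X$, and put
\[
z_j=x_j/x_0\quad(1\le j\le n),\qquad y=x_{n+1}/x_0 .
\]
The $z_j$ are \'etale coordinates at $x$, so the derivations $\partial_j=\partial/\partial z_j$ preserve $\mathcal{O}_{X,x}$.

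The forms $d\log g$ with $0\ne g\in\mathcal{O}_{X,x}$ generate $\Omega^1(\log E)$ at the generic point of $E$. Choose a basis $d\log g_1,\dots,d\log g_n$ among them. By the definition of the log discrepancy,
\begin{equation}\label{jac}
v\bigl(\det(\partial_jg_i/g_i)\bigr)=-A .
\end{equation}

Introduce variables $\xi=(\xi_1,\dots,\xi_n)$, and set
\[
\theta=\sum_j\xi_j\partial_j,\qquad \tau(f)=\sum_{m\ge0}\frac{\theta^mf}{m!}\,t^m\quad(f\in\F),
\]
where $\theta\xi_j=0$. The series $\tau(f)$ is the expansion of $f$ along the line $z+t\xi$.

Let $K$ be an algebraic closure of $\F(\xi)$. A $\C$-derivation $\partial$ of $K$ is determined by $p=\partial z$ and $q=\partial\xi$, which are arbitrary vectors in $K^n$. It acts on power series through their coefficients, and the chain rule gives
\begin{equation}\label{chain}
\partial\tau(f)=\sum_j\tau(\partial_jf)\,(p_j+tq_j).
\end{equation}
Given a valuation $u$, we call $\partial$ \emph{logarithmic} if $u(\partial f)\ge u(f)$ for all $f$.

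\begin{lem}\label{ext}
There is an extension $u$ of $v$ to $K$, discrete on $\F(\xi)$, with the following properties. Here $O$ is the valuation ring of $u$.
\begin{enumerate}
\item The pairs $(p,q)$ given by logarithmic derivations form a lattice $\mathcal{H}\subset K^{2n}$. For each $i$ there is a logarithmic derivation $D_i$ with $D_ig_j=\delta_{ij}g_j$.
\item With $M(t)=\bigl(\tau(\partial_jg_i)/g_i\bigr)_{i,j}$, we have
\[
\mathcal{H}=\{(p,q):\ M(t)(p+tq)\in O[[t]]^n\}.
\]
\item $\theta$ is logarithmic, and at least one $\theta g_i/g_i$ is a unit.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the graded algebra
\[
\mathcal{A}=O_v[\,\theta^mg_i/g_i:\ m\ge1,\ 1\le i\le n\,]\subset\F[\xi].
\]
For $f\in O_v$ we have $\theta f\in\sum_iO_v\,\theta g_i/g_i$. Hence $\theta\mathcal{A}\subset\mathcal{A}$, and $\xi_j=\theta z_j\in\mathcal{A}$. For fixed $i$, the elements $\theta^mg_i$ $(m\ge1)$ lie in the Noetherian ring $O_v[\xi]$, so they are $O_v[\xi]$-combinations of finitely many of them. Thus $\mathcal{A}$ is finitely generated.

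Each $\mathcal{A}_m$ is a free $O_v$-module of rank $\dim\F[\xi]_m$, so the special fibre of $\mathcal{A}$ has dimension $n$. Lift a homogeneous system of parameters to homogeneous elements $Q_1,\dots,Q_n\in\mathcal{A}$. By Nakayama's lemma in each degree, $\mathcal{A}$ is finite over $O_v[Q]$. In particular, the $Q_i$ form a transcendence basis of $\F(\xi)$ over $\F$. Take the Gauss valuation
\[
u\Bigl(\sum c_\alpha Q^\alpha\Bigr)=\min_\alpha v(c_\alpha)
\]
on $\F(Q)$, and extend it to $K$. Then $\mathcal{A}\subset O$.

A derivation is logarithmic on $\F(Q)$ if and only if all $\partial g_i/g_i$ and $\partial Q_i$ lie in $O$. It is then logarithmic on $K$. Indeed, the property is preserved by unramified extensions and by adjoining roots of a uniformizer. In residue characteristic zero, every finite extension is contained in one obtained by these two operations. Since $d\log g_i$ and $dQ_i$ form a basis of $\Omega_{K/\C}$, this proves (1).

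If $\partial$ is logarithmic, then $\partial\theta^mg_i\in g_iO$ for all $i$ and $m\ge0$. Conversely, these conditions give $\partial g_i/g_i\in O$ and $\partial\mathcal{A}\subset O$, so $\partial$ is logarithmic. By \eqref{chain}, this is (2).

Since $\theta\mathcal{A}\subset\mathcal{A}$, the derivation $\theta$ is logarithmic. If no $\theta g_i/g_i$ were a unit, all generators $\theta^mg_i/g_i$ would have positive valuation. This contradicts $u(Q_1)=0$.
\end{proof}

For $\mu\in O$, consider the lattice
\[
\Lambda_\mu=\{\mu p+q:\ (p,q)\in\mathcal{H}\}\subset K^n .
\]
Up to scale, it records how logarithmic derivations move the point $t=1/\mu$ of the line.

\begin{lem}\label{transport}
For every $\mu\in O$ we have $\cov\Lambda_\mu\le A$.
\end{lem}

\begin{proof}
Let $\mathcal{H}_0=\{p:(p,0)\in\mathcal{H}\}$. Since $1-\mu t$ is a unit of $O[[t]]$, Lemma \ref{ext}(2) shows that $(p,-\mu p)\in\mathcal{H}$ if and only if $p\in\mathcal{H}_0$. The map $(p,q)\mapsto(p,\mu p+q)$ has determinant one. Therefore
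\[
\cov\Lambda_\mu=\cov\mathcal{H}-\cov\mathcal{H}_0,
\]
which does not depend on $\mu$.

Let $\mathbf{p}$ and $\mathbf{q}$ be the matrices with columns $D_iz$ and $D_i\xi$. By \eqref{jac}, $u(\det\mathbf{p})=A$. The $n$-th finite difference of the polynomial $\mu\mapsto\det(\mu\mathbf{p}+\mathbf{q})$ is $n!\det\mathbf{p}$. So one of its values at $\mu=0,1,\dots,n$ has valuation at most $A$.
\end{proof}

Define
\begin{equation}\label{abeta}
a=\min_ju(\xi_j),\qquad \beta=A-na .
\end{equation}
After renumbering, $u(\xi_1)=a$. We have $a\ge0$ because $\xi_j\in\mathcal{A}$. For $(p,q)\in\mathcal{H}$ we have $p\in O^n$ and $q\in\xi_1O^n$, so
\begin{equation}\label{incl}
\Lambda_\mu\subset\xi_1O^n\quad\text{whenever } u(\mu)\ge a .
\end{equation}
Lemma \ref{transport} then gives $\beta\ge0$.

Put $\xi'=\xi/\xi_1$. The plane section lying over our line has the equation
\[
P(X_0,X_1,X_2)=F(X_0,\ X_0z+X_1\xi',\ X_2)\in O[X_0,X_1,X_2].
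\]
The coefficient of $X_2^d$ is a unit, and $P$ vanishes at $o=[1:0:y]$. By our choice of coordinates, the reduction $\bar P$ meets the line $X_1=0$ in $d$ distinct points. In particular $P_{X_2}(o)$ is a unit.

The number $\beta$ controls how close $P$ is to a singular curve.

\begin{prop}\label{pencil}
Let $G\in\C[X_0,X_1,X_2]$ be a form of degree $d$. If $c\in K$ and $u(c)>\beta$, then the curve $P+cG=0$ is smooth. This includes $c=0$.
\end{prop}

\begin{proof}
Suppose $w=(w_0,w_1,w_2)\in O^3$ is a primitive vector representing a singular point. Its reduction is a singular point of $\bar P$, so $w_1$ is a unit. Put
\[
W=(w_0,\ w_0z+w_1\xi',\ w_2),\qquad \phi=(F_{x_1},\dots,F_{x_n})(W).
\]
The vector $W$ is primitive. Both $P_{X_2}(w)=F_{x_{n+1}}(W)$ and $P_{X_0}(w)=F_{x_0}(W)+\phi\cdot z$ reduce to zero. As $X$ is smooth, $\phi$ must be primitive. We also have $\phi\cdot\xi'=P_{X_1}(w)\in cO$.

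Apply a logarithmic derivation $\partial$ to $P(w)+cG(w)=0$. The terms containing $\partial w$ vanish, since $w$ is singular. Hence
\[
\phi\cdot\Bigl(w_0p+\frac{w_1}{\xi_1}(q-q_1\xi')\Bigr)=-G(w)\,\partial c\ \in\ cO .
\]
Because $q_1/\xi_1\in O$, we obtain $\phi\cdot\Lambda_\mu\subset c\,\xi_1O$ for $\mu=w_0\xi_1/w_1$. Together with \eqref{incl}, this gives $\cov\Lambda_\mu\ge na+u(c)>A$, contrary to Lemma \ref{transport}.
\end{proof}

\section{Plane curves with bad reduction}\label{seccurve}

In this section $(K,u)$ is any discretely valued field containing $\C$, with $u$ rational valued and trivial on $\C$, and $O$ is its valuation ring. Let $P\in O[X_0,X_1,X_2]$ be a form of degree $d$ whose $X_2^d$-coefficient is a unit. Assume that $P$ vanishes at $o=[1:0:y]$ with $y\in O$, and that $P_{X_2}(o)$ is a unit.

Let $W_l$ be the degree $l$ part of $O[X_0,X_1,X_2]/(P)$. Expanding $f/X_0^l$ at $o$ in the parameter $U=X_1/X_0$ gives a map
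\[
\sigma_l:W_l\longrightarrow O[U]/(U^{dl+1}).
\]
Let $e_l$ be the least valuation of a maximal minor of $\sigma_l$. If $P=0$ is smooth over $K$, then $\sigma_l$ is injective by B\'ezout's theorem, so $e_l$ is finite.

\begin{prop}\label{curve}
Let $\beta\ge0$. Assume that $P+cG=0$ is smooth for every complex form $G$ of degree $d$ and every $c\in\overline K$ with $u(c)>\beta$. Then
\[
e_l\le\tfrac12(d-1)\beta\,l^2+o(l^2).
\]
\end{prop}

Besides stable reduction, the proof uses two known results.

\begin{itemize}
\item[(a)] \cite[Theorem A]{BE} Let $\mathcal{C}$ be a regular projective model of a smooth curve over a complete discrete valuation ring. Let $\mathcal{M}$ be a line bundle that is ample on the generic fibre, and let $Z$ be an effective vertical $\mathbb{Q}$-divisor. If $\mathcal{M}$ and $\mathcal{M}+Z$ are nef, then $H^0(l\mathcal{M}+\lfloor lZ\rfloor)/H^0(l\mathcal{M})$ has length
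\[
\tfrac12(2\mathcal{M}\cdot Z+Z^2)\,l^2+o(l^2).
\]
\item[(b)] \cite{dJO} Let $B$ be a regular scheme and $D\subset B$ a normal crossing divisor. Suppose a stable curve of locally constant topological type over $B\setminus D$ extends stably over the generic points of $D$. Then it extends stably over $B$. The same holds for pointed curves, as one sees by attaching fixed curves of distinct large genera at the marked points.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{curve}]
The hypothesis is a condition on the valuations of the roots of the discriminant of $P+cG$. Both it and $e_l$ are unchanged by extension of the valued field. So we may assume $O=\kappa[[\pi]]$ with $\kappa$ algebraically closed, and we adjoin roots of $\pi$ whenever needed.

Let $C$ be the generic fibre of the plane model $\{P=0\}\subset\mathbb{P}^2_O$. Write $\bar P=P_1P_2$, where $\Gamma=\{P_1=0\}$ is the irreducible component through $\bar o$. It has multiplicity one, so $P_1$ and $P_2$ are coprime.

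\medskip\noindent\textbf{Step 1: a formula for $e_l$.}
Let $\widetilde W_l\subset H^0(C,\mathcal{O}(l))$ be the lattice of sections without a pole along $\Gamma$. These are the sections with integral expansion at $o$. The same description holds at any $O$-point reducing to a smooth point of $\bar P$ on $\Gamma$.

Let $\mathcal{C}$ be a regular semistable model dominating the plane model, and let $\mathcal{M}$ be the pullback of $\mathcal{O}(1)$. Denote the components of the special fibre by $E_i$, with $E_1$ the strict transform of $\Gamma$. The intersection form on the $E_i$ with $i\ne1$ is negative definite. So there is a unique $\mathbb{Q}$-divisor $Z$ supported on them with
\[
(\mathcal{M}+Z)\cdot E_i=0\qquad(i\ne1).
\]
It is effective, and $(\mathcal{M}+Z)\cdot E_1=d$.

Take $f\in\widetilde W_l\setminus\pi\widetilde W_l$, and write $\operatorname{div}f+lZ=H+V$ with $H$ horizontal and $V$ vertical. Then $V$ does not contain $E_1$, and $V\cdot E_i=-H\cdot E_i\le0$ for $i\ne1$. Hence $V\ge0$. This shows
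\[
\widetilde W_l=H^0(l\mathcal{M}+\lfloor lZ\rfloor).
\]
It also shows that the reduction of $f$ vanishes at $\bar o$ to order at most $(H+V)\cdot E_1=dl$. So $\widetilde W_l\to O[U]/(U^{dl+1})$ is a split injection, and
\[
e_l=u(\pi)\operatorname{length}(\widetilde W_l/W_l).
\]
The colength of $W_l$ in $H^0(l\mathcal{M})$ is $O(l)$, because the direct image of $\mathcal{O}_{\mathcal{C}}$ differs from the structure sheaf of the plane model by a coherent sheaf supported on the special fibre. Since $Z^2=-\mathcal{M}\cdot Z$, (a) gives
\begin{equation}\label{energy}
\operatorname{length}(\widetilde W_l/W_l)=\tfrac12(\mathcal{M}\cdot Z)\,l^2+o(l^2).
\end{equation}

\medskip\noindent\textbf{Step 2: moving $C$ in a pencil.}
Choose general complex linear forms $\lambda,\lambda'$. They cut out $2d$ disjoint sections $b_1,\dots,b_d$ and $b_1',\dots,b_d'$ of $\mathcal{C}$. Their common zero is not on $\bar P$, and neither vanishes at a point of $\{P_1=P_2=0\}$. We number the sections so that $b_1$ and $b_1'$ reduce to smooth points of $\bar P$ on $\Gamma$. No other marked point has either of these reductions.

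Each $E_i$ meets as many $b_j$ as $b_j'$. A component carrying marked points has at least two of them, and either carries or is connected to a third. So it is not contracted in the stable marked model. Thus each component of the stable model also meets as many $b_j$ as $b'_j$.

Put $G=\lambda^{d-1}\lambda'$. Fix a rational number $\beta'>\beta$ and an element $\gamma\in O$ with $u(\gamma)=\beta'$. Consider the family
\[
P+\gamma cG=0\quad\text{over}\quad B=\operatorname{Spec}O[c]_{(\pi,c)},
\]
marked by the constant sections $b_j,b_j'$. By hypothesis, all roots of its discriminant in $c$ have negative valuation. So the discriminant is a power of $\pi$ times a unit on $B$, and the family is smooth away from $\pi=0$.

After adjoining a root of $\pi$, the family has stable reduction at the generic point of $\pi=0$. By (b) it extends to a stable marked curve over $B$. Every node of the closed fibre has an \'etale local equation $s_1s_2=\pi^m$, since the family is smooth away from $\pi=0$. So each node persists along $\pi=0$ with the same thickness.

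Let $C'$ be the generic member of the family, considered over the discrete valuation ring $O[c]_{(\pi)}$, which we complete and whose residue field we close. Let $\mathcal{C}$ and $\mathcal{C}'$ now denote the minimal resolutions of the stable marked models of $C$ and $C'$. We have shown that their special fibres have the same intersection matrix and the same distribution of marked points.

We check that \eqref{energy} applies to both models. Each plane model is smooth at the reductions of $b_1$ and $b_1'$. The strict transform of $\Gamma$ carries these two marked points, and carries or is connected to a third. So it survives in the stable model, as the component meeting $b_1$.

The vertical part of $\operatorname{div}(\lambda/\lambda')$ has degree zero on every component, so it is a multiple of the fibre. It is zero because $\lambda/\lambda'$ is a unit along $\Gamma$. Hence $[\lambda:\lambda']$ is a morphism to $\mathbb{P}^1$. The plane model is finite over this $\mathbb{P}^1$, so by normality the morphism factors through the plane model, and $\mathcal{M}=\mathcal{O}(\sum b_j)$.

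It follows that $\mathcal{M}\cdot Z$ is the same for $C$ and $C'$. So it suffices to bound $u(\pi)\operatorname{length}(\widetilde W_l/W_l)$ for $C'$.

\medskip\noindent\textbf{Step 3: the generic member.}
Consider $P+\epsilon G=0$ over $O[[\epsilon]]$. Expand at $b_1$ the monomials of degree $l$ whose $X_2$-degree is less than $d$. This gives a matrix over $O[[\epsilon]]$ with infinitely many rows. Let $m_l$ be the least $\epsilon$-order of a maximal minor of its reduction modulo $\pi$. In such a minor the coefficient of $\epsilon^{m_l}$ is a unit. Substituting $\epsilon=\gamma c$, we find for $C'$
\begin{equation}\label{ml}
u(\pi)\operatorname{length}(\widetilde W_l/W_l)\le\beta' m_l .
\end{equation}

By elementary divisors, $m_l=\sum_{j\ge1}\dim I_j$. Here $I_j\subset(\kappa[X]/\bar P)_l$ consists of the initial terms $f_0$ of those $f=\sum_{i<j}\epsilon^if_i$ which vanish to order at least $j$ along $\Gamma$ on the surface $\bar P+\epsilon G=0$. Near the generic point of $\Gamma$ this surface is the plane, with $\epsilon=-P_1P_2/G$. So
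\[
\sum_{i<j}(-P_1P_2)^i\,G^{j-1-i}f_i\in(P_1^j).
\]
Therefore $P_1$ divides $f_0$, and $G^{j-1}f_0/P_1\in(P_1^{j-1},P_2)$. This ideal is the unit ideal or a complete intersection, and $G$ vanishes at none of its points. Hence $f_0\in(P_1^j,\bar P)$.

Put $e=\deg P_1\ge1$. We obtain
\[
m_l\le\sum_{j\ge1}\dim(\kappa[X]/P_2)_{l-je}=\frac{d-e}{2e}\,l^2+O(l)\le\frac{d-1}{2}\,l^2+O(l).
\]
Combine this with \eqref{ml} and Step 2, and let $\beta'$ decrease to $\beta$.
\end{proof}

\section{The stability threshold}

\subsection{The main inequality}

\begin{prop}\label{estimate}
For $0<\eta<1$ there is a constant $c_\eta>0$, depending only on $n$, $d$ and $\eta$, such that for every $E$, with $a$ and $\beta$ as in \eqref{abeta},
\begin{equation}\label{mainineq}
(n+1)S(E)\le A+(d-1)a+\frac{d-1}{d}\,\beta-c_\eta\bigl((d-\eta)a-T(E)\bigr)_+ .
\end{equation}
\end{prop}

\begin{proof}
We use the notation of Section \ref{secline}, except that $K$ is now the discretely valued field $\F(\xi)$ and $O$ is its valuation ring.

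Consider the tautological $K$-point $(z,y)$ of $X$. The completed local ring there is $K[[Z_1,\dots,Z_n]]$ with $Z_j=x_j/x_0-z_j$. A function $f\in\F$ has the expansion $\hat f=\sum_\alpha\partial^\alpha f\cdot Z^\alpha/\alpha!$.

The series $Y_i=\hat g_i/g_i-1$ are also coordinates. The coefficient of $Y^\alpha$ in $\hat f$ is $\prod_i\binom{D_i}{\alpha_i}f$, so
\begin{equation}\label{bounded}
\hat f\in f\cdot O[[Y]] .
\end{equation}
The arc $Z=t\xi$ is given by $Y_i=\tau(g_i)/g_i-1\in tO[[t]]$. By Lemma \ref{ext}(3), one of these series has a unit as its linear coefficient. So there are coordinates $(t,\zeta_2,\dots,\zeta_n)$ of $O[[Y]]$ in which the arc is $\zeta=0$, with parameter $t$.

Our plane is cut out by the linear forms
\[
\ell_j=(x_j-z_jx_0)-\xi_j'(x_1-z_1x_0),\qquad 2\le j\le n .
\]
Their expansions have the form
\[
\ell_j/x_0=\sum_iB_{ji}(t)\,\zeta_i\quad\bmod(\zeta)^2,\qquad B_{ji}\in O[[t]] .
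\]
At the origin, the Jacobian of $(Z_1,\ell_2/x_0,\dots,\ell_n/x_0)$ with respect to $(t,\zeta)$ is $\xi_1\det B(0)$. By \eqref{jac} its valuation is $A$. Hence
\begin{equation}\label{detB}
u(\det B(0))=A-a .
\end{equation}

Let $\{f_m\}$ be a basis of $R_k$ compatible with $v$. Define a norm on $R_k\otimes K$ by $\nu(\sum c_mf_m)=\min(u(c_m)+v(f_m))$. Then
\[
\deg(R_k\otimes O,\nu)=\sum_mv(f_m).
\]
By \eqref{bounded}, all coefficients of the expansion of $f/x_0^k$ in $(t,\zeta)$ have valuation at least $\nu(f)$.

Put $X_0=x_0$, $X_1=x_1-z_1x_0$ and $X_2=x_{n+1}$. The monomials $\ell^\alpha X^\gamma$ of degree $k$ with $\gamma_2<d$ form a basis of $R_k\otimes O$. Filter this lattice by the conditions $|\alpha|\ge i$. The graded pieces are
\[
V_i=\Sym^i(O^{n-1})\otimes W_l,\qquad l=k-i .
\]
Write $\nu_i$ for the induced norms, $r_i=\binom{i+n-2}{n-2}$, and $J=dl+1$.

Take the part of degree $i$ in $\zeta$ of the expansion, modulo $t^J$. This defines an injective map
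\[
\rho_i=\Theta_i\circ(1\otimes\sigma_l):\ V_i\longrightarrow\Sym^i(O^{n-1})\otimes O[t]/(t^J),
\]
where $\Theta_i$ substitutes $U=\xi_1t$ and multiplies by $\Sym^iB(t)$. By the preceding remark on coefficients, $\nu_i\le\nu_{\rho_i}$.

The matrix $\Theta_i$ is integral and block triangular with respect to the powers of $t$. By \eqref{detB},
\[
u(\det\Theta_i)=r_i\Bigl(\frac{iJ}{n-1}(A-a)+\frac{J(J-1)}{2}\,a\Bigr).
\]
Complete the columns of $1\otimes\sigma_l$ by standard basis vectors to a square matrix whose determinant has valuation $r_ie_l$. Multiply by $\Theta_i$ and apply the Laplace expansion. This gives
\begin{equation}\label{block}
\deg(V_i,\nu_{\rho_i})\le u(\det\Theta_i)+r_ie_l .
\end{equation}

Propositions \ref{pencil} and \ref{curve} bound $e_l$. Moreover,
\[
\sum_{i=0}^kr_i\,il\sim\frac{(n-1)k^{n+1}}{(n+1)!},\qquad \sum_{i=0}^kr_i\,l^2\sim\frac{2k^{n+1}}{(n+1)!}.
\]
Summing \eqref{block}, we get
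\begin{equation}\label{sum}
\sum_i\deg(V_i,\nu_{\rho_i})\le\frac{dk^{n+1}}{(n+1)!}\Bigl((A-a)+da+\frac{d-1}{d}\beta+o(1)\Bigr).
\end{equation}
Since $\sum_mv(f_m)=\sum_i\deg(V_i,\nu_i)$, formula \eqref{Slim} yields \eqref{mainineq} without its last term.

To obtain that term, suppose $(d-\eta)a>T(E)$. Let $\nu^0$ be the norm on $V_i\otimes K$ defined by the lattice $V_i$. Then $\nu_i\le\nu^0+kT(E)$.

Let $V_i'\subset V_i\otimes K$ be the tensor product of $\Sym^i(K^{n-1})$ with the space of sections vanishing at $o$ to order at least $(d-\eta)k$. On $V_i'$ we have $\nu_{\rho_i}\ge\nu^0+(d-\eta)ka$. For $i\le\eta k/(2d)$ its dimension is at least $r_i(\eta k/2-O(1))$. Thus $\sum_i\dim V_i'\ge c'_\eta k^n$ for large $k$, with $c'_\eta>0$ depending only on $n$, $d$ and $\eta$.

By \eqref{mono}, $\sum_i\deg(V_i,\nu_i)$ is smaller than the left side of \eqref{sum} by at least $c_\eta'((d-\eta)a-T(E))k^{n+1}$. This proves \eqref{mainineq}.
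\end{proof}

\begin{proof}[Proof of Theorem \ref{gen}]
Since $a,\beta\ge0$ and $na+\beta=A$, we have $a+\beta/d\le A/\min\{n,d\}$. Substitute this in \eqref{mainineq}.
\end{proof}

\subsection{Eckardt points}

We use Pukhlikov's multiplicity bound (\cite[Proposition 5]{Pu}, see also \cite{dFEM}): if $D\sim_{\mathbb{Q}}L$ is effective, then $\mult_xD\le1$ outside a finite subset of $X$.

\begin{lem}\label{gap}
If $x\in X$ is not an Eckardt point and $D\sim_{\mathbb{Q}}L$ is effective, then $\mult_xD\le d-1/d$.
\end{lem}

\begin{proof}
Let $H_x$ be the tangent hyperplane section, and let $\Gamma\subset X$ be a prime divisor that is not a cone with vertex $x$. If $\Gamma\not\subset H_x$, intersecting with $H_x$ gives $2\mult_x\Gamma\le\deg\Gamma$. If $\Gamma\subset H_x$, then $\deg\Gamma\le d$ and $\mult_x\Gamma\le\deg\Gamma-1$. In both cases
\[
\mult_x\Gamma\le(1-1/d)\deg\Gamma .
\]
The prime divisors that are cones with vertex $x$ are components of $H_x$. Their degrees add up to at most $d-1$, and each has coefficient at most one in $D$ by Pukhlikov's bound. As $\deg D=d$, the remaining part of $D$ has degree at least one. The lemma follows.
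\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The inequality is Theorem \ref{gen}.

Suppose that $x=[1:0:\dots:0]$ is an Eckardt point with tangent hyperplane $x_{n+1}=0$. Then $F\equiv G(x_1,\dots,x_n)$ modulo $x_{n+1}$, and $\ord_xx_{n+1}=d$. A basis of $R_k$ is given by the products $x_{n+1}^jx_0^{k-i-j}h$, where $h$ runs through a basis of $(\C[x_1,\dots,x_n]/G)_i$. Such a product vanishes at $x$ to order at least $i+dj$.

The pairs $(i,j)/k$ are asymptotically distributed on the standard triangle with density proportional to the $(n-2)$-th power of the first coordinate. The barycenter is $(n-1,1)/(n+1)$. So the exceptional divisor of the blow-up of $x$ has $A=n$ and $S\ge(n-1+d)/(n+1)$, and equality holds in the theorem.

Conversely, assume $d>n$ and $\delta(L)=n(n+1)/(n+d-1)$. Take a sequence of divisors $E$ with $A/S\to\delta(L)$. Rescale each $v$, together with $u$, so that $A=1$. Then \eqref{mainineq} reads
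\[
(n+1)S\le\frac{n+d-1}{n}-(d-1)\Bigl(\frac1n-\frac1d\Bigr)\beta-c_\eta\bigl((d-\eta)a-T\bigr)_+ .
\]
Hence $\beta\to0$, $a\to1/n$ and $\liminf T\ge d/n$. Choose effective divisors $D=\frac1k\operatorname{div}f\sim_{\mathbb{Q}}L$ with $\liminf v(D)\ge d/n>1$.

By Izumi's inequality, $v(D)$ is at most the multiplicity of $D$ along the center of $v$. Pukhlikov's bound then shows that the center is a closed point $x$, once we discard finitely many terms of the sequence.

We next bound $v(\mathfrak{m}_x)$ from below. For $\lambda<1$, the multiplier ideal $\mathcal{J}(\lambda D)$ is trivial outside a finite set. By Nadel vanishing \cite[9.4.8]{Laz}, its colength is at most $N=h^0(K_X+L)$. So it contains $\mathfrak{m}_x^N$ near $x$, which gives $Nv(\mathfrak{m}_x)+1>\lambda v(D)$. Letting $\lambda\to1$, we find a fixed number $s>0$ such that
\[
s\le v(\mathfrak{m}_x)\quad\text{and}\quad s\le a
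\]
far enough along the sequence.

On series $h=\sum h_jt^j$ with $u(h_j)\ge ja$, consider the Gauss valuation
\[
u_s(h)=\min_j\bigl(u(h_j)-j(a-s)\bigr).
\]
It is defined on $\tau(g)$ for every $g\in\mathcal{O}_{X,x}$, and logarithmic derivations do not decrease it.

Choose $n$ elements $(p,q)$ of $\mathcal{H}$ whose vectors $q$ form a basis of $\Lambda_0$, and form the matrix with columns $p+tq$. Since $p_j=\partial(z_j-z_j(x))$, we have $u(p_j)\ge v(\mathfrak{m}_x)$. So all entries of this matrix have $u_s\ge s$. Looking at the coefficient of $t^n$ and using Lemma \ref{transport}, we see that its determinant has $u_s\le1-n(a-s)=ns+\beta$. By \eqref{chain} and Cramer's rule,
\[
u_s(\tau(\partial_jg))\ge u_s(\tau(g))-(s+\beta)\qquad(g\in\mathcal{O}_{X,x}).
\]

Regard $f$ as an element of $\mathcal{O}_{X,x}$, and let $m=\mult_xf$. Some derivative of $f$ of order $m$ is a unit, so
\[
u_s(\tau(f))\le m(s+\beta).
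\]
On the other hand, $u(\theta^jf)\ge\max\{v(f),ja\}$ for every $j$. This gives $u_s(\tau(f))\ge(s/a)\,v(f)$. Therefore
\[
\mult_xD\ge\frac{s}{s+\beta}\cdot\frac{v(D)}{a}.
\]
The right side has lower limit at least $d$. By Lemma \ref{gap}, $x$ is an Eckardt point far enough along the sequence.
\end{proof}

\subsection{Examples}

\begin{enumerate}
\item For cubic surfaces, Theorem \ref{main} recovers the minimum $\delta(-K_X)=3/2$ of \cite{AZ1}. The least value of $\delta(-K_X)$ is $6/5$ for smooth cubic threefolds and $2$ for smooth quartic threefolds. The least value of $\delta(L)$ is $6/5$ for smooth quartic surfaces and $12/7$ for smooth quintic threefolds.

\item Let $X$ be a smooth surface of degree $d$ containing a line $E$. Then $T(E)=1$, and
\[
\operatorname{vol}(L-tE)=d-2t-(d-2)t^2\qquad(0\le t\le1).
\]
So $3S(E)=1+\frac{d-1}{d}$. This is the right side of \eqref{mainineq} at $(a,\beta)=(0,1)$. The blow-up of an Eckardt point realizes the value at the other end, $(a,\beta)=(1,0)$.
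\end{enumerate}

\end{document}
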